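# The Erdős–Szekeres exponent in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $ES_d(n)$ be the least $N$ such that any $N$ points in general position in $\mathbb R^d$ include $n$ points in convex position. For every fixed $d\ge3$ we prove that
$$ES_d(n)\le 2^{O(n^{1/(d-1)}\log^3 n)}.$$
The previous upper bound was $2^{o(n)}$, with an iterated-logarithm saving in the exponent. Together with the construction of Károlyi and Valtr, our bound gives $ES_d(n)=2^{n^{1/(d-1)+o(1)}}$, confirming the exponent conjectured by Füredi.

## 1. Introduction

A set in $\mathbb R^d$ is in *general position* if no $d+1$ of its points lie on a hyperplane. It is in *convex position* if each of its points is a vertex of its convex hull.

### Previous results

In the plane, Erdős and Szekeres [6, 7] showed that $2^{n-2}<ES_2(n)\le 4^n$, and Suk [15] proved that $ES_2(n)=2^{n+o(n)}$. Hu, Shao and Shen [9] recently reduced the error term to $O(n^{1/3})$.

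For $d\ge3$, the rate of growth has remained unknown. Károlyi and Valtr [10] proved that
$$ES_d(n)\ge 2^{c_dn^{1/(d-1)}}. \tag{1}$$
Füredi conjectured that this is sharp up to the value of $c_d$ (see [14, Section 5]).

The best upper bound is due to Pohoata and Zakharov [14], who proved that $ES_d(n)=2^{o(n)}$ for $d\ge 3$. Their exponent is $O(n/\log_{(5)}n)$, where $\log_{(5)}$ is the five-fold iterated logarithm. The refinements they describe only reduce the number of iterations. Chen and Pohoata [4] have since shown that a Ramsey function on which that proof relies is doubly exponential. To our knowledge, no bound of the form $2^{n^{1-\varepsilon}}$ was known in any fixed dimension.

### New results

**Theorem 1.** *For every $d\ge3$ there is a constant $C_d$ such that, for all $n>d$,*
$$ES_d(n)\le 2^{C_d\,n^{1/(d-1)}\log^3n}.$$
*Hence, by (1),*
$$\lim_{n\to\infty}\frac{\log\log ES_d(n)}{\log n}=\frac1{d-1}.$$

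Equivalently, the number of points in convex position guaranteed among $N$ points in general position in $\mathbb R^d$ is $(\log N)^{d-1-o(1)}$. This determines the exponent in every dimension. The exact form of Füredi's conjecture, without the factor $\log^3n$, is not proved here.

We prove a stronger statement, which allows degenerate point sets and finds large clusters.

**Theorem 2.** *For every $d\ge3$ there is a constant $C$ with the following property. Let $n,\ell>d$ and $T=\exp(Cn^{1/(d-1)}\log^3n)$. Suppose that the finite set $P\subset\mathbb R^d$ has no $\ell$ points on a hyperplane and that $|P|\ge \ell T$. Then there are sets $X_1,\dots,X_n\subseteq P$, each of size at least $|P|/T$, such that*
$$\operatorname{conv}X_i\cap\operatorname{conv}\bigcup_{j\ne i}X_j=\varnothing\qquad\text{for every }i.$$

Theorem 1 follows by taking $\ell=d+1$ and one point from each $X_i$. Theorem 2 also improves the fraction $2^{-o(n)}$ in the positive fraction theorem of [14].

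Furukawa [8] studied the least number $ES_d(\ell,n)$ of points that forces either $\ell$ points on a hyperplane or $n$ points in general and convex position. He proved an upper bound of $\ell\cdot2^{o(n)}$ and a lower bound of order $\ell\cdot 2^{c_dn^{1/(d-1)}}$. Theorem 2 gives
$$ES_d(\ell,n)\le \ell\cdot2^{O(n^{1/(d-1)}\log^3n)}.$$
Indeed, if $|P|\ge\ell n^dT$, then representatives of the $X_i$ can be chosen greedily in general position, since each must avoid at most $n^d$ hyperplanes.

### Method

Our starting point is the argument by which Conlon, Fox, He, Mubayi, Suk and Verstraëte [5, Section 3] prove their planar positive fraction theorem. In a simplicial partition, few triples of cells have a line transversal, because a transversal can be moved until it is determined by two of the cells. Randomly selected cells therefore behave like points in general position. Bukh and Vasileuski [3] use a related argument with polynomial partitions.

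We observe that the cells in this argument may come from different partitions, at unrelated scales. We can therefore apply it to all levels of a partition tree at once. This reduces the problem to a statement about binary trees (Section 2), which we prove by an entropy argument and a weighted count (Sections 3–5).

Besides elementary facts about convexity and entropy, we use two published results.

**Partition theorem** (Matoušek [12]). *Let $Q\subset\mathbb R^d$ be finite, let $2\le s<|Q|$ be an integer, and put $r=|Q|/s$. Then $Q$ can be partitioned into classes $Q_j$ with $s\le|Q_j|<2s$, each contained in a relatively open simplex $\sigma_j$, so that every hyperplane crosses $O_d(r^{1-1/d})$ of the $\sigma_j$.* A hyperplane *crosses* a simplex if it meets it without containing it.

**First selection lemma** (Bárány [1]; see [13, Section 9.1] for this form). *For every $e\ge1$ there is $c_e>0$ such that, for large $k$ and any $k$ points in general position in $\mathbb R^e$, some point lies in the interior of at least $c_ek^{e+1}$ of the $e$-simplices they span.*

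**Notation.** Fix $d\ge3$ and put $D=d-1$. Constants in $O(\cdot)$ and $\gtrsim$ depend only on $d$. Logarithms and entropies are natural unless a base is shown. For a word $\omega\in\{\pm1\}^h$, write $\omega_{<i}$ and $\omega_{\le i}$ for its prefixes of lengths $i-1$ and $i$. For $B\subseteq[h]$, write $B_{<i}=B\cap[i-1]$.

## 2. Reduction to binary trees

A *tree system of height $h$* consists of a set $\Omega\subseteq\{\pm1\}^h$ with $|\Omega|\ge2^{h-1}$ and, for each $\omega\in\Omega$, vectors
$$w_1(\omega),\dots,w_h(\omega)\in\mathbb R^d,$$
any $d$ of which are linearly independent. No relation is assumed between the vectors of different words.

A set $B\subseteq[h]$ is *admissible at $\omega$* if some linear functional is positive on $w_i(\omega)$ for all $i\in B$. Subsets of admissible sets are admissible.

For $\omega\in E\subseteq\Omega$, let $B_E(\omega)$ be the set of positions $i$ such that some word of $E$ first differs from $\omega$ at position $i$. Call $E$ *exposed* if $B_E(\omega)$ is admissible at $\omega$ for every $\omega\in E$.

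**Theorem 3.** *For all sufficiently large $h$, every tree system of height $h$ has an exposed set of size $\gtrsim(h/\log^2h)^{d-1}$.*

As a model, suppose that $\Omega=\{\pm1\}^h$ and $w_i(\omega)=\omega_iv_i$ for fixed vectors $v_i$. Then the sign vectors of the $\Theta(h^{d-1})$ cells of the arrangement $\{v_i^\perp\}$ form an exposed set. Theorem 3 says that no tree system is much worse.

In the rest of this section we deduce Theorem 2 from Theorem 3.

**Lemma 4.** *Let $R\ge4$ and $\ell>d$. Suppose that the finite set $Q\subset\mathbb R^d$ has no $\ell$ points on a hyperplane and that $|Q|\ge R\ell$. Then there is a nonempty list of pairs $(Q_j,\Delta_j)$ such that:*

- *$Q_j\subseteq Q\cap\Delta_j$ and $|Q_j|\ge|Q|/R$;*
- *$\Delta_j$ is a compact $d$-dimensional convex polytope with $O(1)$ vertices;*
- *every hyperplane meets at most an $O(R^{-1/d})$ fraction of the $\Delta_j$.*

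*Proof.* Apply the partition theorem with $s=\lceil|Q|/R\rceil$. Then $r\ge R/2$, and there are more than $r/2$ classes. Each class has at least $\ell$ points, so each $\sigma_j$ is $d$-dimensional. Hence every hyperplane that meets $\sigma_j$ crosses it.

Move the facets of $\sigma_j$ slightly inward and take the closure. If the simplex is unbounded, also intersect it with a large cube. This gives a polytope with $O(1)$ vertices and $Q_j\subseteq\Delta_j\subseteq\sigma_j$. ∎

The next lemma adapts the transversal argument of [5].

**Lemma 5.** *Take any $d+1$ lists given by Lemma 4 with the same $R$, possibly for different sets $Q$. Choose one polytope from each list, uniformly and independently. The probability that some hyperplane meets all the chosen polytopes is $O(R^{-1/d})$.*

*Proof.* Let $V$ be the set of all vertices of the chosen polytopes, and suppose that the hyperplane $\{f=0\}$ meets each polytope. In the $(d+1)$-dimensional space of affine functions, consider the polyhedral cone of those $g$ that satisfy, for all $x\in V$,
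$$f(x)\ge0\ \Rightarrow\ g(x)\ge0,\qquad f(x)\le0\ \Rightarrow\ g(x)\le0.$$
This cone contains $f$. It contains no line, because $V$ affinely spans $\mathbb R^d$. So it has an extreme ray, and a generator $g$ of that ray vanishes at $d$ affinely independent points of $V$.

Each polytope has a vertex with $g\ge0$ and a vertex with $g\le0$, so it meets $\{g=0\}$. The $d$ points come from at most $d$ of the polytopes. Thus one of the polytopes meets a hyperplane spanned by vertices of the other $d$.

Once those other $d$ polytopes are fixed, there are only $O(1)$ such hyperplanes. Each meets the remaining polytope with probability $O(R^{-1/d})$. A union bound completes the proof. ∎

*Proof of Theorem 2, assuming Theorem 3.* Take $h=\lceil C'n^{1/D}\log^2n\rceil$, where $C'=C'(d)$ is large. Then $h$ is large, and Theorem 3 gives exposed sets of size at least $n$. Put $R=h^{d(d+2)}$. For large $C$ we have $R^{h+1}\le T$.

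**Building the tree.** For every $Q\subseteq P$ with $|Q|\ge R\ell$, fix a list as in Lemma 4. Put $P_\varnothing=P$. Recursively, for each word $v$ of length at most $h$, choose two pairs
$$(P_{v+},\Delta_{v+}),\qquad(P_{v-},\Delta_{v-})$$
from the list of $P_v$, uniformly and independently, with replacement. The list exists because $|P_v|\ge|P|/R^{h}\ge R\ell$.

For $\omega\in\{\pm1\}^h$, put
$$X_\omega=P_{\omega+},\qquad K_0(\omega)=\Delta_{\omega+},\qquad K_i(\omega)=\Delta_{(\omega_{<i},\,-\omega_i)}\quad(1\le i\le h).$$
Then $|X_\omega|\ge|P|/T$ and $X_\omega\subseteq K_0(\omega)$. If $\omega'$ first differs from $\omega$ at position $i$, then $X_{\omega'}\subseteq K_i(\omega)$.

Call $\omega$ *good* if no hyperplane meets $d+1$ of the polytopes $K_0(\omega),\dots,K_h(\omega)$. Condition on the pairs chosen for the words $\omega_{\le1},\dots,\omega_{\le h}$. The polytopes $K_0(\omega),\dots,K_h(\omega)$ are then independent and uniform in fixed lists. By Lemma 5, $\omega$ fails to be good with probability
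$$O(h^{d+1}R^{-1/d})=O(1/h)\le1/2.$$
Fix an outcome in which the set $\Omega$ of good words has size at least $2^{h-1}$.

For each $\omega\in\Omega$, choose points $x_i(\omega)\in K_i(\omega)$ for $0\le i\le h$, and set $w_i(\omega)=x_0(\omega)-x_i(\omega)$. Since $\omega$ is good, any $d$ of these vectors are linearly independent. We have obtained a tree system. Let $E$ be an exposed set with $|E|\ge n$.

**Convex position.** Fix $\omega\in E$, and write $B=B_E(\omega)$ and $K_i=K_i(\omega)$. It suffices to show that
$$K_0\cap\operatorname{conv}\bigcup_{i\in B}K_i=\varnothing.$$
Since the $K_i$ are convex, this is equivalent to the emptiness of
$$Z=\bigl\{(y_0,\dots,y_h)\in K_0\times\dots\times K_h:\ y_0\in\operatorname{conv}\{y_i:i\in B\}\bigr\}.$$

The set $Z$ is closed. It is also relatively open in the product. Indeed, any $d+1$ of the $y_i$ are affinely independent, so at a point of $Z$ Carathéodory's theorem places $y_0$ in the interior of a $d$-simplex with vertices among the $y_i$, $i\in B$.

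Because $B$ is admissible, $(x_0(\omega),\dots,x_h(\omega))\notin Z$. The product is connected, so $Z=\varnothing$. Any $n$ of the sets $X_\omega$, $\omega\in E$, are therefore as required. ∎

## 3. Counting in a tree system

From now on, fix a tree system of large height $h$, and let $m\ge1$ be the largest size of an exposed set. We may assume that $m\le h^D$, as otherwise Theorem 3 holds. In particular, $\log m\le D\log h$.

### A potential function

As in proofs of the cups–caps theorem, we label each state by the size of the largest configuration compatible with it.

Let $v\in\{\pm1\}^k$ and $A\subseteq[k]$. Define $\phi(v,A)$ to be the largest size of a set $E\subseteq\Omega$ of words beginning with $v$ such that $A\cup B_E(\omega)$ is admissible at $\omega$ for every $\omega\in E$. The set $E$ may be empty.

We have $\phi(\varnothing,\varnothing)=m$. For a word $\omega$ of length $h$, we have $\phi(\omega,A)=1$ if $\omega\in\Omega$ and $A$ is admissible at $\omega$, and $\phi(\omega,A)=0$ otherwise.

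For $k<h$, put $A'=A\cup\{k+1\}$. Then
$$\phi(v,A)\ge\phi(vs,A)\quad(s=\pm1),\qquad \phi(v,A)\ge\phi(v+,A')+\phi(v-,A'). \tag{2}$$
The first inequality is immediate. For the second, take the union of two optimal sets. For each word, the only new position of first difference that can arise is $k+1$.

Let $\pi_{v,A}$ be the probability distribution on $\{\pm1\}$ with $\pi_{v,A}(s)$ proportional to $\phi(vs,A')$. Take it to be uniform if both values are zero. By (2),
$$\phi(vs,A')\le\pi_{v,A}(s)\,\phi(v,A). \tag{3}$$
Fix a sign $\lambda(v,A)$ to which $\pi_{v,A}$ gives probability at most $1/2$. When $\omega$ and $B\subseteq[h]$ are given, we abbreviate
$$\lambda_i=\lambda(\omega_{<i},B_{<i}).$$

The following is a halving argument, in the spirit of mistake bounds in online learning [11].

**Lemma 6.** *If $B$ is admissible at $\omega\in\Omega$, then*
$$\sum_{i\in B}\log\frac1{\pi_{\omega_{<i},B_{<i}}(\omega_i)}\le\log m.$$
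*In particular, at most $\log_2m$ indices $i\in B$ satisfy $\omega_i=\lambda_i$.*

*Proof.* The sequence $\phi(\omega_{\le i},B\cap[i])$, $0\le i\le h$, starts at $m$ and ends at $1$. At a step $i\notin B$ it does not increase, by (2). At a step $i\in B$ it is multiplied by at most $\pi_{\omega_{<i},B_{<i}}(\omega_i)$, by (3). ∎

Given $S\subseteq[h]$ and $0<q<1$, define for $B\subseteq S$ the weight $W(\omega,B)=\prod_{i=1}^hW_i$, where
$$W_i=\begin{cases}q&\text{if }i\in B,\\ 1-q&\text{if }i\in S\setminus B\text{ and }\omega_i\ne\lambda_i,\\ 1&\text{otherwise.}\end{cases}$$

**Lemma 7.** *For all such $S$ and $q$,*
$$\sum_{\omega\in\Omega}\ \sum_{\substack{B\subseteq S\\ B\text{ admissible at }\omega}}W(\omega,B)\le2^hm.$$

*Proof.* The factor $W_i$ depends only on $\omega_{\le i}$ and $B\cap[i]$, so we may define
$$\Phi_k=\sum_{v\in\{\pm1\}^k}\ \sum_{A\subseteq S\cap[k]}W_1\cdots W_k\,\phi(v,A).$$
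Write $\lambda=\lambda(v,A)$ and $\bar\lambda=-\lambda$. From (2) we obtain
$$\phi(v+,A)+\phi(v-,A)\le2\phi(v,A)$$
and
$$q\bigl(\phi(v+,A')+\phi(v-,A')\bigr)+\phi(v\lambda,A)+(1-q)\phi(v\bar\lambda,A)\le2\phi(v,A).$$
Use the first inequality when $k+1\notin S$ and the second when $k+1\in S$. In both cases $\Phi_{k+1}\le2\Phi_k$. Finally, $\Phi_0=m$, and $\Phi_h$ is the sum in the statement. ∎

### Disjoint families of admissible sets

The exponent $D=d-1$ comes from the next lemma. Its proof orders hyperplanes along a line, as in line shellings [2].

**Lemma 8.** *For each $\omega\in\Omega$ there is a family $\mathcal J_\omega$ of $D$-element subsets of $[h]$, with $|\mathcal J_\omega|\gtrsim h^D$, and there are sets $A_{\omega,J}$ with $J\subseteq A_{\omega,J}\subseteq[h]$ for $J\in\mathcal J_\omega$, such that:*

1. *both $A_{\omega,J}$ and $[h]\setminus A_{\omega,J}$ are admissible at $\omega$;*
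2. *the families $\{B:J\subseteq B\subseteq A_{\omega,J}\}$, for $J\in\mathcal J_\omega$, are pairwise disjoint.*

*Proof.* Write $w_i=w_i(\omega)$. Choose a basis $e_1,\dots,e_d$ such that no $w_i$ has first coordinate zero and $e_d$ is not in the span of any $D$ of the $w_i$. After negating $e_1$ if necessary, at least $h/2$ of the vectors have positive first coordinate.

Positive rescaling does not affect admissibility, so we may write these vectors as
$$w_i=(1,y_i,t_i),\qquad y_i\in\mathbb R^{d-2}.$$
By the choice of $e_d$, any $D$ of the $y_i$ are affinely independent. By the first selection lemma, there is a point $z$ that lies in the interior of $\operatorname{conv}\{y_j:j\in J\}$ for $\gtrsim h^D$ sets $J$ of size $D$. Let $\mathcal J_\omega$ consist of these sets.

For $J\in\mathcal J_\omega$, let $f_J$ be the linear functional with $f_J(w_j)=0$ for $j\in J$ and $f_J(e_d)=1$. By linear independence, $f_J(w_i)\ne0$ for all $i\in[h]\setminus J$. Put
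$$A_{\omega,J}=\{i\in[h]:f_J(w_i)\ge0\}.$$
The functional $-f_J$ shows that the complement of this set is admissible. To see that the set itself is admissible, add to $f_J$ a small positive multiple of the first coordinate. This proves (1).

For each $J\in\mathcal J_\omega$, some combination of the $w_j$, $j\in J$, with all coefficients positive has the form $(1,z,\tau_J)$. Suppose that $J\ne J'$ and $J\subseteq A_{\omega,J'}$. Then $f_{J'}$ is nonnegative on every term of this combination and positive on at least one. Therefore
$$0<f_{J'}(1,z,\tau_J)=\tau_J-\tau_{J'}.$$
If the families for $J$ and $J'$ had a common member, we would have both $J\subseteq A_{\omega,J'}$ and $J'\subseteq A_{\omega,J}$. This would give $\tau_J>\tau_{J'}>\tau_J$, a contradiction. ∎

Let
$$\mathcal T=\{(\omega,J):\omega\in\Omega,\ J\in\mathcal J_\omega\},\qquad\text{so that}\qquad|\mathcal T|\gtrsim2^hh^D.$$
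To each $(\omega,J)\in\mathcal T$ attach two sign vectors $\eta,\xi\in\{\pm1\}^h$, defined by
$$\eta_i=1\iff i\in A_{\omega,J},\qquad\qquad \xi_i=\omega_i\eta_i.$$
We write $\xi_S=(\xi_i)_{i\in S}$.

## 4. An entropy lemma

In the model example after Theorem 3, $\xi$ is a cell of one fixed arrangement, so it carries only $O(\log h)$ information about $\omega$. We now show that a sequential form of this property holds in our tree system, on a suitable set of positions.

We use the chain rule and two standard inequalities. *Gibbs' inequality* says that
$$H(X\mid G)\le\mathbb E\log\frac1{\rho(X)}$$
whenever $\rho$ is a probability distribution determined by $G$. *Pinsker's inequality* gives, for a random sign $X$,
$$\log2-H(X)\ge\tfrac12(\mathbb EX)^2. \tag{4}$$

**Lemma 9.** *Any two random variables $X,Y$ with values in $\{\pm1\}$ satisfy*
$$H(Y)\le8H(X\mid XY)+32\bigl(\log2-H(X)\bigr).$$

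*Proof.* If $|\mathbb EX|\ge1/4$, then by (4) the last term is at least $1>\log2$, and we are done. So assume that $X$ takes each value with probability at least $3/8$.

Negating $X$ or $Y$ changes none of the entropies. We may therefore assume that $\varepsilon=\Pr(Y=-1)\le1/2$ and that
$$b=\Pr(X=-1,Y=-1)\ge\varepsilon/2.$$
Then $\Pr(X=1,Y=-1)\le1/4$, and so $a=\Pr(X=1,Y=1)\ge1/8$.

The function $g(a,b)=a\log\frac{a+b}a+b\log\frac{a+b}b$ is homogeneous of degree one and nondecreasing in each variable. The event $XY=1$ contributes exactly $g(a,b)$ to $H(X\mid XY)$. Hence
$$H(X\mid XY)\ge g(a,b)\ge g\Bigl(\frac{1-\varepsilon}8,\frac\varepsilon8\Bigr)=\frac{H(Y)}8.\qquad∎$$

**Lemma 10.** *There are sets $S\subseteq[h]$ and $\mathcal T'\subseteq\mathcal T$ with the following properties.*

1. *$|\mathcal T'|\gtrsim2^hh^D$, and $J\subseteq S$ for every $(\omega,J)\in\mathcal T'$.*
2. *Let $(\omega,J)$ be uniform in $\mathcal T'$, and put*
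$$F_i=(J,\ \omega_{<i},\ \xi_{S\cap[i]}),\qquad\beta_i=\mathbb E[\omega_i\mid F_i].$$
*Then $\sum_{i=1}^h\mathbb E\beta_i^2=O(\log h)$.*

*Proof.* First let $(\omega,J)$ be uniform in $\mathcal T$. Independently, form $S$ by including each element of $[h]$ with probability $p=1/64$, independently of the others. Put
$$G_i=(S_{<i},\ \omega_{<i},\ \xi_{S_{<i}}),\qquad L=\sum_{i=1}^hH(\xi_i\mid G_i).$$
The event $i\in S$ is independent of $(G_i,\omega_i,\xi_i)$.

**Step 1: bounding $L$.** By Lemma 8, for each $t=\pm1$ the set $B^t=\{i\in S:\eta_i=t\}$ is admissible at $\omega$. Both $B^{+1}_{<i}$ and $B^{-1}_{<i}$ are determined by $G_i$, since $\eta_j=\omega_j\xi_j$. So the distribution
$$\rho_i=\pi_{\omega_{<i},\,B^{\eta_i}_{<i}}$$
is determined by $(G_i,\eta_i)$. Applying Lemma 6 to both sets gives
$$\sum_{i\in S}\log\frac1{\rho_i(\omega_i)}\le2\log m.$$
Take expectations, and use the independence of the event $i\in S$ and Gibbs' inequality. This gives
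$$p\sum_{i=1}^hH(\omega_i\mid\eta_i,G_i)\le2\log m. \tag{5}$$

Since $h$ is large, $|\mathcal T|\ge2^h$. Therefore
$$H(\omega\mid S)=H(\omega)\ge H(\omega,J)-H(J)\ge h\log2-D\log h.$$
On the other hand, given $S$, reveal $\omega$ and $\xi_S$ one position at a time. The chain rule, together with the fact that conditioning reduces entropy, gives
$$H(\omega\mid S)\le H(\omega,\xi_S\mid S)\le\sum_{i=1}^h\bigl(H(\omega_i\mid G_i)+pH(\xi_i\mid G_i)\bigr).$$
Combining the last two displays,
$$\sum_{i=1}^h\bigl(\log2-H(\omega_i\mid G_i)\bigr)\le D\log h+pL. \tag{6}$$

Now apply Lemma 9 conditionally on $G_i$, with $X=\omega_i$ and $Y=\xi_i$, so that $XY=\eta_i$. Summing over $i$ and using (5) and (6), we get
$$L\le\frac{16\log m}p+32D\log h+32pL.$$
Since $32p=1/2$, the last term can be absorbed into the left side. Thus
$$pL\le32\log m+D\log h\le33D\log h. \tag{7}$$

**Step 2: fixing $S$.** Let $\kappa_i(t\mid g)=\Pr(\xi_i=t\mid G_i=g)$, and define
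$$\Gamma=\sum_{i\in S}\log\frac1{\kappa_i(\xi_i\mid G_i)}.$$
Then $\Gamma\ge0$ and $\mathbb E\Gamma=pL$. Also, $\Pr(J\subseteq S)=p^D$. By (7) and Markov's inequality, the event
$$J\subseteq S\quad\text{and}\quad\Gamma\le66Dp^{-D}\log h$$
has probability at least $p^D/2$.

Fix a value of $S$ for which this event has conditional probability at least $p^D/2$. Let $\mathcal T'$ be the set of pairs for which it then holds. This proves property 1.

**Step 3: bounding the biases.** Now let $(\omega,J)$ be uniform in $\mathcal T'$, keeping $S$ and the functions $\kappa_i$ fixed. All entropies below refer to this new distribution. Gibbs' inequality gives
$$\sum_{i\in S}H(\xi_i\mid J,G_i)\le\mathbb E\Gamma=O(\log h).$$
Reveal $J$ first. Then, for $i=1,\dots,h$, reveal $\xi_i$ if $i\in S$, followed by $\omega_i$. The chain rule gives
$$h\log2\le\log|\mathcal T'|=H(J)+\sum_{i\in S}H(\xi_i\mid J,G_i)+\sum_{i=1}^hH(\omega_i\mid F_i).$$
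As $H(J)\le D\log h$, it follows that
$$\sum_{i=1}^h\bigl(\log2-H(\omega_i\mid F_i)\bigr)=O(\log h).$$
Applying (4) conditionally on each $F_i$ proves property 2. ∎

## 5. Proof of Theorem 3

Take $S$ and $\mathcal T'$ from Lemma 10, and set
$$q=\frac1{\log^2h}.$$
By Lemma 8, the sets $B$ with $J\subseteq B\subseteq A_{\omega,J}$ are admissible at $\omega$, and for fixed $\omega$ no $B$ arises from two different sets $J$. Lemma 7 therefore gives
$$2^hm\ge\sum_{(\omega,J)\in\mathcal T'}\ \sum_{J\subseteq B\subseteq S\cap A_{\omega,J}}W(\omega,B). \tag{8}$$

### Writing the sum as an expectation

Choose $(\omega,J)$ uniformly from $\mathcal T'$. Let $U=(U_1,\dots,U_h)$ consist of independent uniform variables in $[0,1]$, independent of $(\omega,J)$.

Construct a random set $B$ by considering $i=1,\dots,h$ in order. At step $i$ the sign $\lambda_i=\lambda(\omega_{<i},B_{<i})$ is already known. Use $U_i$ to put $i$ in $B$ with the probability shown below. The last column is $W_i$ divided by the probability of the decision actually taken. Where two decisions are possible, they give the same ratio.

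| Case | Probability that $i\in B$ | Ratio |
|---|---|---|
| $i\notin S$ | $0$ | $1$ |
| $i\in J$ | $1$ | $q$ |
| $i\in S\setminus J,\ \eta_i=1,\ \omega_i=\lambda_i$ | $q/(1+q)$ | $1+q$ |
| $i\in S\setminus J,\ \eta_i=1,\ \omega_i\ne\lambda_i$ | $q$ | $1$ |
| $i\in S\setminus J,\ \eta_i=-1,\ \omega_i=\lambda_i$ | $0$ | $1$ |
| $i\in S\setminus J,\ \eta_i=-1,\ \omega_i\ne\lambda_i$ | $0$ | $1-q$ |

Given $(\omega,J)$, the possible outcomes are exactly the sets $B$ in the inner sum of (8). Let $N_+$ and $N_-$ count the indices that fall in the third and sixth rows, respectively. Then (8) becomes
$$2^hm\ge|\mathcal T'|\,q^D\,\mathbb E\bigl[(1+q)^{N_+}(1-q)^{N_-}\bigr]. \tag{9}$$
It remains to bound this expectation below by a positive constant.

### The two counts nearly cancel

Put
$$\Lambda=\mathbb E(N_++N_-),\qquad\delta=\mathbb E(N_+-N_-),\qquad I=\sum_{i=1}^h\mathbb E\beta_i^2=O(\log h).$$

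Each index in the third row satisfies $\omega_i=\lambda_i$. Conditionally on $(\omega,J)$ and the earlier decisions, it enters $B$ with probability at least $q/2$. Since $B$ is always admissible at $\omega$, Lemma 6 gives
$$\frac q2\,\mathbb EN_+\le\log_2m. \tag{10}$$

Let $\theta_i$ be the indicator of the event that $i\in S\setminus J$ and $\xi_i=\lambda_i$. Since $\xi_i=\omega_i\eta_i$, this event occurs exactly in the third and sixth rows. Thus
$$N_++N_-=\sum_i\theta_i,\qquad N_+-N_-=\sum_i\theta_i\eta_i=\sum_i\theta_i\xi_i\omega_i.$$

By construction, $B_{<i}$ and $\lambda_i$ are determined by $J$, $\omega_{<i}$, $\xi_{S_{<i}}$ and $U$. Also, $\theta_i=0$ for $i\notin S$. Hence $\theta_i\xi_i$ is determined by $(F_i,U)$. Since $U$ is independent of $(\omega,J)$, we have $\mathbb E[\omega_i\mid F_i,U]=\beta_i$. By the Cauchy–Schwarz inequality,
$$|\delta|=\Bigl|\sum_i\mathbb E[\theta_i\xi_i\beta_i]\Bigr|\le\sqrt{\Lambda I}. \tag{11}$$

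Combining (10) and (11),
$$\Lambda=2\,\mathbb EN_+-\delta\le\frac{4\log_2m}q+\frac{\Lambda+I}2.$$
So $\Lambda\le8q^{-1}\log_2m+I=O(\log^3h)$, and then (11) gives $|\delta|=O(\log^2h)$.

### Conclusion

For $|t|\le1/2$ we have $\log(1+t)\ge t-t^2$. By Jensen's inequality and the choice $q=1/\log^2h$,
$$\mathbb E\bigl[(1+q)^{N_+}(1-q)^{N_-}\bigr]\ge\exp(q\delta-q^2\Lambda)\ge e^{-O(1)}.$$
Substituting this into (9) and using $|\mathcal T'|\gtrsim2^hh^D$, we obtain
$$m\gtrsim(qh)^D=\Bigl(\frac h{\log^2h}\Bigr)^{d-1}.$$
This proves Theorem 3, and with it Theorems 2 and 1. ∎
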